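\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The range of gauge-string duality]{The range of gauge-string duality in $SO(N)$ lattice gauge theory in the large $N$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gauge-string duality, lattice gauge theory, 't Hooft limit, first-order transition, mean-field approximation}
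\subjclass[2020]{81T13, 81T25, 82B20, 82B26}

\begin{abstract}
Chatterjee expressed the large $N$ limits of Wilson loop expectations in $SO(N)$ lattice gauge theory on $\zz^d$ as sums over string trajectories, for all sufficiently small inverse couplings $\beta$. This paper determines how small $\beta$ has to be. As $d\to\infty$, the formula holds for $|\beta|\le (c_*-o(1))/d$ and fails for $|\beta|\ge(c_*+o(1))/d$, where $c_*=1.605\ldots$ is explicit. In every dimension it holds for $|\beta|\le 1/(30(d-1))$. In high dimensions the breakdown is caused by a first-order phase transition, and with periodic boundary conditions the formula is valid all the way up to the transition. The string sum itself converges much further, up to couplings of order $d^{-1/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A lattice gauge theory is a random assignment of matrices to the edges of $\zz^d$. Its basic observables are the Wilson loop variables, which are traces of products of these matrices along closed paths. Their expectations are expected to simplify when the order $N$ of the matrices tends to infinity, and to be described in this limit by a theory of strings. Chatterjee \cite{ch} proved a statement of this kind for the group $SO(N)$. He showed that if the inverse coupling $\beta$ satisfies $|\beta|\le\beta_0(d)$, then the limiting expectations are absolutely convergent sums over trajectories of strings on the lattice. His proof yields a value of $\beta_0(d)$ of order $d^{-5}$. He asked where the formula breaks down, and whether the limiting free energy has a singularity in dimensions higher than two \cite[Section 18, Problems 3 and 4]{ch}.

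The result has been extended in several directions: to $SU(N)$ by Jafarov \cite{ja}, to a full $1/N$ expansion by Chatterjee and Jafarov \cite{cj}, to sums over planar maps by Borga, Cao and Shogren-Knaak \cite{bcs}, and to the heat-kernel action by Lemoine \cite{le}. In all of these the coupling is assumed to be sufficiently strong, with no claim about the true range. An explicit range was obtained by Shen, Zhu and Zhu \cite{szz}. They proved uniqueness of the infinite volume limit, a mass gap and the factorization of Wilson loops for $|\beta|<1/(32(d-1))$ and large $N$, though not the string formula. Their method was adapted to the area law by Cao, Nissim and Sheffield \cite{cns} and to $U(N)$ by Nissim \cite{ni}.

Less is known in the opposite direction. In two dimensions there is the third-order transition of Gross and Witten \cite{gw} and Wadia \cite{wa}. In high dimensions, non-rigorous mean-field calculations have long predicted a first-order transition \cite{gl,dz}. Van Enter and Shlosman \cite{es} proved first-order transitions for certain strongly nonlinear modifications of the action. We know of no such proof for the Wilson action in the large $N$ limit.

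This paper finds the range of Chatterjee's formula in high dimensions. The largest possible $\beta_0(d)$ is asymptotic to $c_*/d$, where $c_*=1.605\ldots$ is the value suggested by mean-field theory. For each fixed large $d$, the limiting free energy has a discontinuous derivative at a coupling close to $c_*/d$, and on tori the formula holds exactly up to that coupling. In addition, we prove the formula in every dimension on an explicit interval that contains the interval of \cite{szz}.

The results have two limitations. The sharp statements need $d$ to be large, and say nothing about $d=3$ or $d=4$. Also, the endpoint of the range is identified exactly only for periodic boundary conditions; for arbitrary boundary conditions it is identified up to a factor $1+o(1)$.

The main difficulty is that the formula must be proved beyond the point where the mean-field equations acquire a second, ordered solution. We therefore do not try to show that the master loop equation has only one solution. We show that it has only one solution in which the field exerted on each edge by its neighbours is small in operator norm. A separate energy-entropy argument shows that the gauge theory selects such a solution.

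Section \ref{not} fixes the notation, and the results are stated in Section \ref{results}.

\section{Notation and the lattice string theory}\label{not}
Throughout, $d\ge2$, $\beta\in\rr$, and
\[
D:=2(d-1),\qquad b:=D|\beta|,\qquad \kappa:=d^{-1/5}\log d .
\]
The letters $C$ and $c$ denote positive constants that may change from line to line. They are absolute unless stated otherwise.

\subsection{Loops and trajectories}
Edges of $\zz^d$ are directed, and $e^{-1}$ is the reverse of $e$. In sets of edges, $e$ and $e^{-1}$ are identified. Closed paths are considered up to cyclic rotation. A `backtrack' is a pair of consecutive edges $ee^{-1}$, and a `loop' is a closed path with no backtracks. Erasing backtracks from a closed path leads to a unique loop \cite[Lemma 2.1]{ch}. A `loop sequence' $s$ is a finite sequence of loops, in which null loops are ignored, and $|s|$ is its total length. A `plaquette' is a loop of length four. Sums over plaquettes count each unit square once.

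A `staple' of $e$ is a path $\sigma$ of three edges such that $e\sigma^{-1}$ is a plaquette. Each edge has $D$ staples, and they are edge-disjoint. Two distinct edges lie in at most one common plaquette; if they do, we call them `neighbours'.

Take a non-null loop sequence $s$ and a location in one of its loops. Write this loop as $e\rho$, starting from that location. The following `moves' replace it by one or two closed paths.
\begin{itemize}
\item For each way of writing $\rho=\rho'e^{-1}\rho''$, the negative splitting $(\rho',\rho'')$, of weight $1/|s|$.
\item For each way of writing $\rho=\rho'e\rho''$, the positive splitting $(e\rho',e\rho'')$, of weight $-1/|s|$.
\item For each staple $\sigma$ of $e$, the negative deformation $\sigma\rho$, of weight $\beta/|s|$, and the positive deformation $e\sigma^{-1}e\rho$, of weight $-\beta/|s|$.
\end{itemize}
All backtracks are erased after the move. A splitting never produces a null loop, because a nonempty path in which no edge is immediately followed by its reverse cannot be erased completely.

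A `vanishing trajectory' $X$ is a finite succession of moves that ends at the null sequence. Its weight $w_\beta(X)$ is the product of the weights of its moves. Let $\mx(s)$ be the set of vanishing trajectories from $s$, and $\mx_k(s)$ the subset of those with $k$ deformations. These are the definitions of \cite{ch}; different moves with the same outcome are counted separately. Put
\[
G_\beta(s):=\sum_{X\in\mx(s)}|w_\beta(X)|,\qquad \psi_\beta(s):=\sum_{X\in\mx(s)}w_\beta(X),
\]
the second sum being defined when the first is finite. Both equal $1$ when $s$ is null.

\subsection{The gauge theory}
For real $N\times N$ matrices let $\tr:=N^{-1}\Tr$, $\ip AB:=\tr(A^TB)$, $\|A\|_2:=\ip AA^{1/2}$ and $|A|:=(A^TA)^{1/2}$. The operator norm is $\|A\|$. We always take $N\ge3$.

A configuration assigns $Q_e\in SO(N)$ to each edge, with $Q_{e^{-1}}=Q_e^T$, and $Q_\rho$ is the product along a path $\rho$. Lattice gauge theory on a finite set $\Lambda\subseteq\zz^d$, or on a torus, is the probability measure with density
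\[
Z^{-1}\exp\Bigl(N\beta\sum_p\Tr Q_p\Bigr)
\]
with respect to product Haar measure, where $p$ runs over the plaquettes of $\Lambda$ or of the torus.

Call a sequence of measures $\mu_N$ on $SO(N)$ configurations `admissible' if the following holds for each finite set $A$ of edges of $\zz^d$ and all large $N$: given all other variables, $(Q_e)_{e\in A}$ has density proportional to $\exp(N\beta\sum_{p\cap A\ne\emptyset}\Tr Q_p)$. This covers the setting of \cite{ch}, where $\mu_N$ is the theory on a set $\Lambda_N$ increasing to $\zz^d$. It also covers growing tori, arbitrary boundary conditions and infinite volume Gibbs measures. For closed paths $\rho_1,\dots,\rho_n$, let
\[
\phi_N(\rho_1,\dots,\rho_n):=\ee_{\mu_N}(\tr Q_{\rho_1}\cdots\tr Q_{\rho_n}).
\]
We say that the `string formula' holds if, for every loop sequence $s$,
\begin{equation}\label{formula}
G_\beta(s)<\infty\quad\text{and}\quad\lim_{N\to\infty}\phi_N(s)=\psi_\beta(s).
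\end{equation}

The `local field' at $e$ is $H_e:=\beta\sum_\sigma Q_\sigma$, the sum being over the staples of $e$. Thus $\ip{H_e}{Q_e}=\beta\sum_{p\ni e}\tr Q_p$. Let
\[
h_e:=\|H_e\|,\qquad q_e:=\|H_e\|_2^2 ,
\]
so that $h_e\le b$ and $q_e\le h_e^2$. Finally, $X\preceq Y$ means that $\max\{X-Y,0\}\to0$ in probability as $N\to\infty$, with $d$ and $\beta$ fixed.

\section{Main result and corollaries}\label{results}
For $0\le m<1$, define
\[
I(m):=\begin{cases}m^2/2&\text{if }m\le1/2,\\ \frac18-\frac14\log(2-2m)&\text{if }m\ge1/2,\end{cases}
\qquad
\Phi(b):=\sup_{0\le m<1}\Bigl(\frac b4m^4-I(m)\Bigr).
\]
Then $\Phi(b)=0$ precisely when $b\le b_*$, where
\[
b_*:=\min_{0<m<1}\frac{4I(m)}{m^4}=3.210\ldots
\]
The minimum is attained at $m_*=0.889\ldots$. Let $c_*:=b_*/2=1.605\ldots$.

\begin{thm}[Main result: The range of gauge-string duality]\label{main}
For every $\ep>0$ there is a number $d_0(\ep)$ such that the following hold.
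\begin{enumerate}[\upshape(a)]
\item If $d\ge2$ and $|\beta|\le1/(30(d-1))$, the string formula holds for every admissible sequence.
\item If $d\ge d_0(\ep)$ and $|\beta|\le(c_*-\ep)/d$, the string formula holds for every admissible sequence.
\item If $d\ge d_0(\ep)$ and $|\beta|\ge(c_*+\ep)/d$, or if $d\ge2$ and $|\beta|\ge5/(d-1)$, the string formula fails for some sequence of cubes $\Lambda_N$ increasing to $\zz^d$.
\end{enumerate}
\end{thm}

Thus the best constant $\beta_0(d)$ in \cite[Theorem 3.1]{ch} lies between $1/(30(d-1))$ and $5/(d-1)$, and $d\beta_0(d)\to c_*$. In high dimensions the failure is not due to divergence. The next theorem shows that just beyond $c_*/d$ the sum still converges, but to the wrong value.

\begin{thm}[Radius of absolute convergence]\label{radius}
There is an absolute constant $K$ such that $G_\beta(s)\le2K^{|s|}$ for all $s$ whenever $|\beta|\sqrt D\le1/(2K)$. If $|\beta|\sqrt D>1$, then $G_\beta(p)=\infty$ for every plaquette $p$.
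\end{thm}

Now consider the theory on tori of even side lengths $L_N\to\infty$, and let $f_N(\beta)$ be $N^{-2}\log Z$ divided by the number of plaquettes. Replacing the torus by a cube of the same side changes $f_N$ by $o(1)$. The functions $f_N$ are convex and $1$-Lipschitz and vanish at $0$. So every subsequence has a further subsequence along which they converge pointwise. Call any such limit $f$ a `limiting free energy'.

\begin{thm}[First-order transition]\label{first}
There are absolute constants $\delta>0$, $C$ and $d_1$ with the following property. Let $d\ge d_1$, and let $f$ be the limiting free energy along some subsequence. Then there is a number $\beta_c>0$, with $|d\beta_c-c_*|\le C\kappa$, such that:
\begin{enumerate}[\upshape(a)]
\item For $0\le\beta<\beta_c$, the string formula holds on the tori along this subsequence, and $f'(\beta)=\psi_\beta(p)$ for any plaquette $p$.
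\item $f'(\beta_c-)\le Cd^{-1/2}<\delta\le f'(\beta_c+)$.
\item For $\beta>\beta_c$, the string formula fails on the tori along this subsequence.
\end{enumerate}
\end{thm}

If $\beta_c^-$ is the infimum of $\beta_c$ over all limiting free energies, it follows that along the full sequence of tori the string formula holds for $0\le\beta<\beta_c^-$ and fails for $\beta>\beta_c^-$. The constant $c_*$ comes from the following result.

\begin{thm}[Mean-field limit]\label{mf}
If $b\le L$, then every limiting free energy satisfies
\[
0\le\frac D4f(\beta)-\Phi(b)\le C_L\kappa,
\]
where $C_L$ depends only on $L$.
\end{thm}

The factorization and area law results of \cite{ch} also have counterparts in the new range. Below, $\operatorname{area}(l)$ is the least area of a lattice surface with boundary $l$, as defined in \cite[Section 3]{ch}.

\begin{cor}[Factorization and area law]\label{cor}
Under the hypotheses of part \textup{(a)} or \textup{(b)} of Theorem \ref{main}, $\tr Q_l\to\psi_\beta(l)$ in probability for every loop $l$. Under those of part \textup{(b)}, $|\psi_\beta(l)|\le2K^{|l|}(K|\beta|\sqrt D)^{\operatorname{area}(l)}$.
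\end{cor}

\section{Proof sketch}
Given the other edges, $Q_e$ has a law that depends only on $H_e$. Section \ref{onelink} collects what we need about this law. Section \ref{mle} derives the master loop equation and proves part (a) of Theorem \ref{main} by a direct contraction estimate.

Each deformation involves a choice among $D$ staples, which suggests that the string sum converges only when $b$ is small. However, a parity argument shows that in a vanishing trajectory at most half of these choices are free. This gives Theorem \ref{radius} in Section \ref{conv}. In Section \ref{uniq} we allow the matrices $H_e$ to appear as letters in Wilson loops. The master loop equation is then a contraction for all $b\le4$, provided that $d$ is large and every $h_e$ is small.

It remains to show that $h_e$ is small when $b<b_*$. Section \ref{mfsec} proves that the mean-field approximation is accurate, up to an error of $C\kappa N^2$ per edge. This controls the local fields only on average and only in the norm $\|\cdot\|_2$. Section \ref{small} combines it with a local inequality which says that $h_e$ is less than a fixed fraction of the average of $h$ over the neighbours of $e$, except for a contribution from the $q$'s. The local inequality needs $b<4$, and it is important that $b_*<4$. Together, the two estimates force $h_e\preceq C\kappa$ for every edge.

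For Theorem \ref{first}, a chessboard estimate shows that if the average plaquette variable is below a small constant, then so is each individual one. The string formula then applies and shows that the average is $O(d^{-1/2})$. So there is an interval of values that $f'$ cannot take. Forbidden intervals of this kind were used by Biskup and Chayes \cite{bc} to prove first-order transitions for spin systems in high dimensions.

\section{The one-link integral}\label{onelink}
For an $N\times N$ matrix $H$, let
\[
F_N(H):=N^{-2}\log\int_{SO(N)}e^{N^2\ip HQ}\,dQ .
\]
Let $\nu_H$ be the corresponding tilted probability measure, and let $M(H):=\nu_H(Q)$ be its mean. Then $F_N$ is convex, $F_N(0)=0$, $\nabla F_N=M$, $M(0)=0$ and $\|M(H)\|\le1$. In an admissible sequence, the conditional law of $Q_e$ given the other edges is $\nu_{H_e}$ for large $N$.

Let $X$ run over the matrices $E_{ij}-E_{ji}$ with $i<j$, where $E_{ij}$ are the matrix units. Then
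\begin{equation}\label{magic}
\sum_XXBX=B^T-(\Tr B)\,\mathrm{Id},\qquad\sum_XX\Tr(XB)=B^T-B .
\end{equation}
For a smooth matrix-valued function $Y$, let $\partial_XY$ be the derivative of $Y(e^{tX}Q)$ at $t=0$. Invariance of Haar measure and \eqref{magic} give the Schwinger--Dyson equation
\begin{equation}\label{sd}
\nu_H\Bigl(\sum_XX\,\partial_XY\Bigr)=N\,\nu_H\bigl((QH^T-HQ^T)Y\bigr).
\end{equation}

\begin{lmm}\label{basic}
Let $\|\cdot\|_*$ be either $\|\cdot\|$ or $\|\cdot\|_2$. Then
\[
\|M(H)\|_*\le3\|H\|_*,\qquad\|M(H)-H\|_*\le C(\|H\|+N^{-1})\|H\|_* .
\]
If $\|H\|\le5$ and $N\ge C$, then $\ip H{M(H)}\ge F_N(H)\ge c\|H\|_2^2$.
\end{lmm}
\begin{proof}
Let $Y_1:=\tr(QH^T)Q$ and $Y_2:=QH^TQ$. Taking $Y=Q$ in \eqref{sd} gives $(N-1)M(H)=N(H-\nu_H(Y_2))$, which implies the first bound. By \eqref{magic},
\[
\sum_XX\partial_XY_1=(1-N)Y_1+N^{-1}(H-Y_2),\qquad\sum_XX\partial_XY_2=(1-N)Y_2+H-NY_1 .
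\]
In both cases the right side of \eqref{sd} has $\|\cdot\|_*$ norm at most $2N\|H\|\|H\|_*$. Therefore first $\|\nu_H(Y_1)\|_*$, and then $\|\nu_H(Y_2)\|_*$, is at most $C(\|H\|+N^{-1})\|H\|_*$. This gives the second bound.

By the second bound, the derivative of $t\mapsto F_N(tH)$ is at least $t\|H\|_2^2/2$ for $0\le t\le c$. The last claim follows because this derivative is nondecreasing.
\end{proof}

\begin{lmm}\label{whp}
Consider an admissible sequence with $b\le5$. If a closed path $l$ passes exactly once through $e$ or $e^{-1}$, then $|\tr Q_l|\preceq3h_e$. Also, $cq_e\preceq\ip{H_e}{Q_e}$ for every $e$.
\end{lmm}
\begin{proof}
Condition on the other edges and write $H=H_e$. Then $\tr Q_l=\ip B{Q_e}$ with $B$ orthogonal. By Lemma \ref{basic},
\[
\log\nu_H\bigl(e^{\pm N\ip BQ}\bigr)\le N^2\int_0^{1/N}\|M(H\pm tB)\|\,dt\le3N\|H\|+3 .
\]
Also $\nu_H(e^{-N^2\ip HQ})=e^{-N^2F_N(H)}\le e^{-cN^2\|H\|_2^2}$. Both claims follow by Markov's inequality.
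\end{proof}

\subsection{Fields with few large singular values}
Let $g(t):=2t/(1+\sqrt{1+4t^2})$. This is the solution in $(-1,1)$ of $g=t(1-g^2)$. Since $g^2(1-g^2)\le1/4$,
\begin{equation}\label{gcube}
g(t)^3\le t/4\qquad\text{for }t\ge0 .
\end{equation}
For a matrix $H$, let $g(H):=2H(1+\sqrt{1+4H^TH})^{-1}$. Then $\|g(H)\|=g(\|H\|)$ and $\|g(H)-H\|\le\|H\|^3$. By the holomorphic functional calculus, $g$ is Lipschitz in operator norm on $\{\|H\|\le5\}$, uniformly in $N$.

\begin{lmm}\label{gl}
For each $\ep>0$ there is $C_\ep$ such that if $N\ge C_\ep$ and $\|H\|\le5$, then
\[
\|M(H)-g(H)\|\le\ep\|H\|+C_\ep\|H\|_2^2 .
\]
\end{lmm}
\begin{proof}
If $\|H\|$ is small enough in terms of $\ep$, this follows from Lemma \ref{basic}. Moreover, the left side never exceeds $2$. So it suffices to show that the supremum of $\|M(H)-g(H)\|$ over $\|H\|\le5$ and $\|H\|_2\le\eta$ tends to zero as $\eta\to0$ and $N\to\infty$.

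Multiplying on both sides by elements of $SO(N)$, we may assume that $H$ is diagonal, with real entries $t_1,\dots,t_N$. Then $M(H)$ is diagonal too, by invariance under conjugation by diagonal sign matrices. Fix an index $a$, let $H'$ be $H$ with $t_a$ replaced by $0$, and put
\[
\Gamma(t):=N^{-1}\log\nu_{H'}\bigl(e^{NtQ_{aa}}\bigr).
\]
This function is convex, and $M(H)_{aa}=\Gamma'(t_a)$.

Let $S:=\{a\}\cup\{i:|t_i|\le\sqrt\eta\}$, so that $|S^c|\le\eta N$. For a unit vector $x\in\rr^S$, let $R_x$ be a rotation of a plane in $\rr^S$ that takes $x$ to the $a^{\mathrm{th}}$ basis vector. The substitution $Q\mapsto R_xQR_y^T$ turns $Q_{aa}$ into $x^TQy$. It changes $H'$ by a matrix of rank at most $4$ and norm at most $2\sqrt\eta$. Hence, uniformly over unit vectors $x,y\in\rr^S$,
\[
\nu_{H'}\bigl(e^{NtQ_{aa}}\bigr)=e^{O(\sqrt\eta N)}\,\nu_{H'}\bigl(e^{Ntx^TQy}\bigr).
\]
Average this over independent uniformly distributed $x$ and $y$. For fixed $Q$ and $y$, the variable $x^TQy$ has the law of $r\xi$, where $\xi$ is one coordinate of $x$ and $r\le1$ is the length of the projection of $Qy$ on $\rr^S$. For fixed $Q$, the mean of $1-r^2$ is at most $|S^c|/|S|\le2\eta$, so $r^2\ge1-4\eta$ with probability at least $1/2$. The density of $\xi$ is proportional to $(1-\xi^2)^{(|S|-3)/2}$. By Laplace's method,
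\[
\Gamma(t)\to\sup_{|\xi|<1}\Bigl(t\xi+\frac12\log(1-\xi^2)\Bigr)
\]
as $\eta\to0$ and $N\to\infty$, uniformly in $|t|\le6$, $H$ and $a$. The limit has derivative $g$. By convexity, $\Gamma'\to g$ uniformly on $[-5,5]$.
\end{proof}

\subsection{Comparison with scalar fields}
Let $F$ be the even function with $F(t)=t^2/2$ for $0\le t\le1/2$ and $F(t)=t-\frac14\log(2t)-\frac38$ for $t\ge1/2$. Then $F(t)=\sup_{0\le m<1}(tm-I(m))$ for $t\ge0$. The limit in the first part of the next lemma is the orthogonal version of the computation in \cite{gw,wa}.

\begin{lmm}\label{scalar}
As $N\to\infty$, $F_N(t\,\mathrm{Id})\to F(t)$ locally uniformly in $t$. Moreover, $F_N(H)\le\tr F(|H|)+o(1)$, uniformly on bounded sets in operator norm.
\end{lmm}
\begin{proof}
A Haar element of $O(N)$ is obtained from one of $SO(N)$ by multiplying by a fixed reflection with probability $1/2$. A Haar element of $O(N+1)$ is obtained from one of $O(N)$ by appending a $1$ on the diagonal and multiplying by an independent random reflection. These are perturbations of bounded rank and norm. So replacing $SO(N)$ by $O(N)$ or $O(N+1)$, or changing one diagonal entry of $H$ by $O(\|H\|)$, changes $N^2F_N(H)$ by $O(N\|H\|)$. We may therefore assume that $N=2n$ is even, work with either group, and take $t\ge0$ and $H$ diagonal and nonnegative.

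By Weyl's formula, the cosines $x_1,\dots,x_n$ of the rotation angles have, under $\nu_{t\,\mathrm{Id}}$, density proportional to $\prod_{i<j}(x_i-x_j)^2\prod_i(1-x_i^2)^{-1/2}e^{4ntx_i}$. By the standard limit theorem for log-gases (see \cite[Section 2.6]{agz}), their empirical measure converges to the maximizer of $\iint\log|x-y|+4t\int x$ over probability measures on $[-1,1]$. The maximizer has density
\[
\frac{1+2tx}{\pi\sqrt{1-x^2}}\quad\text{if }t\le\frac12,\qquad\frac{2t}\pi\sqrt{\frac{x-1+1/t}{1-x}}\ \text{ on }[1-1/t,1]\quad\text{if }t\ge\frac12 .
\]
Its mean is $F'(t)$. Integrating in $t$ proves the first claim.

For the second, let $z(u):=\log\int_{O(N)}\exp(\sum_au_aQ_{aa})\,dQ$, which is symmetric in $u\in\rr^N$. The two diagonal $n\times n$ blocks of $Q$ have the same singular values. Their joint law is invariant under multiplying either block on either side by an element of $O(n)$. So, given the singular values, the blocks are independent and identically distributed. By the Cauchy--Schwarz inequality, $2z(u',u'')\le z(u',u')+z(u'',u'')$ for $u',u''\in\rr^n$. The same inequality then holds for
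\[
\Theta(u):=z(u)-\frac1N\sum_az(u_a,\dots,u_a).
\]
Maximize $\Theta$ over the vectors whose entries lie in a given finite set. If $(u',u'')$ is a maximizer, so is $(u',u')$. After a permutation, this doubles the multiplicity of any chosen entry, or makes the vector constant. Hence some constant vector is a maximizer, and so $\Theta\le0$. Together with the first claim, this proves the second.
\end{proof}

\section{The master loop equation}\label{mle}
By a `limit point' $\phi$ we mean a pointwise limit of $\phi_N$ along a subsequence, for an admissible sequence. The following form of the master loop equation holds at each single location, as in \cite{cps}. The dots stand for further closed paths, which are the same in all terms.

\begin{lmm}\label{mlelmm}
Every limit point satisfies, for every closed path $e\rho$,
\begin{align}
\phi(e\rho,\dots)&=\sum_{\rho=\rho'e^{-1}\rho''}\phi(\rho',\rho'',\dots)-\sum_{\rho=\rho'e\rho''}\phi(e\rho',e\rho'',\dots)\nonumber\\
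&\qquad+\beta\sum_\sigma\bigl(\phi(\sigma\rho,\dots)-\phi(e\sigma^{-1}e\rho,\dots)\bigr),\label{mleq}
\end{align}
where $\sigma$ runs over the staples of $e$.
\end{lmm}
\begin{proof}
Apply \eqref{sd} to $Q_e$, with $H=H_e$ and with $Y$ equal to $Q_{e\rho}$ times the normalized traces of the other paths. Take $N^{-2}\Tr$ of both sides, and then expectations. The right side gives minus the deformation term in \eqref{mleq}.

On the left we use \eqref{magic}. Differentiating the first $Q_e$ gives $-\tr Q_{e\rho}$, a later $Q_e$ gives $-\tr Q_{e\rho'}\tr Q_{e\rho''}$, and a later $Q_e^T$ gives $\tr Q_{\rho'}\tr Q_{\rho''}$. Each is multiplied by the other traces and has an error $O(1/N)$. Differentiating the other traces contributes $O(1/N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
Here $b\le1/15$. Let $v_m:=16\cdot3^{m-4}/m^2$ for $m\ge2$. This sequence is increasing, with $v_2=4/9$ and $v_4=1$. Let $V(s)$ be the product of $v_{|l|/2}$ over the non-null loops $l$ of $s$. Loops of length $4$ or $6$ repeat no edge, so $|\tr Q_l|\preceq1/5$ for them by Lemma \ref{whp}. Hence $|\phi(s)|\le V(s)$ for every limit point. We claim that
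\begin{equation}\label{contr}
\sum_{\text{moves }s\to s'}|\text{weight}|\,V(s')\le0.99\,V(s)
\end{equation}
for non-null $s$. Averaging \eqref{mleq} over locations expresses $\phi(s)$ as the weighted sum of $\phi(s')$ over all moves. Iterating this $n$ times gives the sum of $w_\beta(X)$ over vanishing trajectories with at most $n$ moves, plus a remainder of size at most $0.99^nV(s)$. Also, \eqref{contr} gives $G_\beta(s)\le V(s)$. So the claim implies \eqref{formula}.

It suffices to prove \eqref{contr} for the moves at one location in a loop of length $2m$, without the factor $1/|s|$. If $m=2$, there are no splittings, and every deformation gives a loop of weight at most $1$. The total is at most $2b<0.99v_2$. If $m\ge3$, no deformation gives the null loop, and the deformations contribute at most
\[
b(v_{m+1}+v_{m+2})\le\frac45\cdot\frac m{m+2}\,v_m .
\]
Successive visits of a loop to $e$ or $e^{-1}$ are at least four steps apart. A visit $r$ steps after the chosen location gives a splitting into loops of lengths at most $2j$ and $2m-2j$, where $j=\lfloor r/2\rfloor$. This is because $r$ is even for a positive splitting and odd for a negative one. These numbers $j$ form a set $J\subseteq[2,m-2]$ with gaps of at least $2$. Since $\sum_{i\le n}1/i\le2+n/8$, both $\sum_J1/j$ and $\sum_J1/(m-j)$ are at most $1+m/32$. Therefore
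\[
\sum_{j\in J}\frac{v_jv_{m-j}}{v_m}=\frac{16}{81}\sum_{j\in J}\Bigl(\frac1j+\frac1{m-j}\Bigr)^2\le\frac{16}{81}\Bigl(\frac{\pi^2}{12}+\frac18+\frac4m\Bigr)\le0.19+\frac45\cdot\frac2{m+2}.
\]
Adding the two bounds gives \eqref{contr}.
\end{proof}

\section{Absolute convergence of the sum over trajectories}\label{conv}
For $\lambda\ge100$, let $v(0):=1$ and $v(n):=\lambda^{n-1}/n^2$ for $n\ge1$. These weights play the role of the Catalan numbers in \cite{ch,cgm}. The function $v$ is nondecreasing, and
\begin{equation}\label{vprop}
v(n+1)\le\lambda v(n),\qquad v(n)\le\frac4\lambda v(n+2),\qquad\sum_{j=1}^{n-1}v(j)v(n-j)\le\frac7\lambda v(n).
\end{equation}

A `marked string' $\omega$ is a finite sequence of closed paths in which some locations are marked. Let $|\omega|$ be its total length and $\#\omega$ the number of marks. An `expansion' of $\omega$ is a loop sequence obtained by replacing each marked edge by one of its staples and erasing backtracks. There are $D^{\#\omega}$ expansions, counted with multiplicity.

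\begin{lmm}\label{count}
There is an absolute constant $K\ge1$ such that for all $\omega$ and $k\ge0$,
\[
\sum_{\text{\upshape expansions }s\text{ \upshape of }\omega}\ \sum_{X\in\mx_k(s)}|w_1(X)|\le K^{|\omega|+k}D^{(\#\omega+k)/2}.
\]
\end{lmm}
\begin{proof}
Call a pair $(s,X)$ in the sum a `history'. View the replacements at the marks as preliminary negative deformations, so that a history has $n:=\#\omega+k$ deformations. Now forget the edges and keep only cyclic words of anonymous letters. The `shape' of a history records the kind of each move, the positions at which it acts, and the pairs of letters that are erased. The weight $|w_1(X)|$ depends only on the shape. A history is determined by its shape and the signed coordinate directions of the first edges of its $n$ staples.

\emph{Step 1: summing over shapes.} After a move, every backtrack straddles one of at most two gaps: the ends of the inserted path, or the closing points of the two pieces. This remains true after each erasure. So a move can be followed by $i$ erasures in at most $2^i$ ways.

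Take $\lambda=100$, and let $V$ be the product of $v$ over the lengths of the words. By \eqref{vprop}, summing $V$ over the possible erasures costs a factor at most $\sum_i(8/\lambda)^i\le2$. Thus the splittings of both kinds at a given position have total $V$ at most $28/\lambda$ times the current value. The deformations of both kinds have total $V$ at most $4\lambda^4$ times the current value. Give each deformation an extra factor $\tau:=1/(8\lambda^4)$, and average over positions. The weighted sum of $V$ then does not increase in one step.

Since $V=1$ for the null sequence, the sum of $\tau^k|w_1(X)|$ over shapes of vanishing trajectories from $s$ is at most $V(s)\le\lambda^{3|\omega|}$. The erasures that produce $s$ form a non-crossing partial matching of at most $3|\omega|$ letters, and there are at most $3^{3|\omega|}$ of these. Hence the sum of $|w_1(X)|$ over all shapes is at most $C^{|\omega|+k}$.

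\emph{Step 2: counting histories of a given shape.} Fix a shape that occurs. Label each letter of $\omega$ by its coordinate axis, and introduce a new symbol $z_i$ for the axis chosen in the $i^{\mathrm{th}}$ deformation. That deformation replaces a label $y$ by $z_iyz_i$ or by $yz_iyz_iy$. Each splitting and each erasure involves two letters that must have the same axis. Let these identifications generate an equivalence relation on labels, and from now on replace labels by their classes. Call a class `new' if it contains no label from $\omega$. If there are $r$ new classes, at most $2^nd^r$ histories have this shape. Since $d\le D$, it remains to show that $2r\le n$.

Call a word `even' if every class occurs in it an even number of times. By backward induction from the null sequence, all words in the history are even. For distinct classes $y,z$ and an even word, let $\chi_{yz}$ be the parity of the number of pairs of positions $i<j$ that carry $y$ and $z$ respectively. By evenness, $\chi_{yz}=\chi_{zy}$, and this parity is invariant under rotation and additive under concatenation of even words. It is unchanged when two adjacent equal letters are erased. Hence its sum over all current words is unchanged by erasures and splittings.

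In a deformation, the classes $y$ and $z$ of the deformed letter and of the new symbol are distinct, because the shape occurs and the two axes of a plaquette differ. Say that the deformation has type $\{y,z\}$. The words $zyz$ and $yzyzy$ differ by one adjacent transposition from $zzy$ and $yzzyy$, which reduce to $y$. So the deformation changes $\chi_{yz}$ and no other parity. If $z$ is new, then $\chi_{yz}$ vanishes both at the start and at the end. Therefore the number of deformations of type $\{y,z\}$ is even.

Each new class $z$ first appears in a deformation of some type $\{y,z\}$, where $y$ has appeared earlier. Different new classes give different types, and each of these types occurs at least twice. Thus $2r\le n$.
\end{proof}

We need one identity from \cite[Section 13]{ch}. For loops $l$ and $l'$, the vanishing trajectories from $(l,l')$ are the interleavings of some $X\in\mx(l)$ and $X'\in\mx(l')$. The weights of the interleavings of $X$ and $X'$ have a common sign and add up to $w_\beta(X)w_\beta(X')$. Hence
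\begin{equation}\label{prod}
G_\beta(l,l')=G_\beta(l)G_\beta(l'),\quad\text{and}\quad\psi_\beta(l,l')=\psi_\beta(l)\psi_\beta(l')\ \text{ when these are defined.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{radius}]
The first claim is Lemma \ref{count} with no marks. Since $\mx_0(p)$ is empty, the lemma also gives
\begin{equation}\label{G1}
G_\beta(p)\le C|\beta|\sqrt D\qquad\text{if }|\beta|\sqrt D\le1/(2K).
\end{equation}
For the second claim, let $G:=G_\beta(p)$, which is the same for all plaquettes. Four negative deformations, each of absolute weight $|\beta|/4$, take $p$ to the null loop. There are $4D$ positive deformations of absolute weight $|\beta|/4$. Each can be followed by two splittings into a pair of plaquettes, of absolute weight $1/8$. By \eqref{prod}, $G\ge|\beta|+bG^2/4$. If $G$ is finite, this forces $b|\beta|\le1$, which is the second claim. It also gives
\begin{equation}\label{G2}
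G_\beta(p)\le4/b\qquad\text{whenever }G_\beta(p)<\infty .\qedhere
\end{equation}
\end{proof}

\section{Uniqueness for small local fields}\label{uniq}
Extend any function $\phi$ of loop sequences to marked strings by letting $\phi(\omega)$ be $\beta^{\#\omega}$ times the sum of $\phi$ over the expansions of $\omega$. For $\phi_N$, this amounts to replacing $Q_e$ by $H_e$ at each marked location. We write $\bar e$ for a marked edge.

\begin{prop}\label{unique}
There is an absolute constant $\alpha>0$ such that the following holds for all large $d$ and all $b\le4$. If an admissible sequence satisfies $h_e\preceq\alpha$ for every $e$, then the string formula holds for it. The same is true along a subsequence.
\end{prop}
\begin{proof}
Let $\lambda:=\max\{100,4K^2\}$, so that $v(n)\ge K^n$ for $n\ge2$, and let $\alpha:=\lambda^{-6}/100$. For a marked string with paths $\rho_1,\dots,\rho_r$, let
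\[
V(\omega):=\alpha^{\#\omega}v(|\rho_1|)\cdots v(|\rho_r|).
\]
Take $d$ so large that $|\beta|\sqrt D\le\min\{\alpha,1/(2K)\}$. By Lemma \ref{count}, $|\psi_\beta(\omega)|\le2V(\omega)$. By hypothesis, any limit point has $|\phi(\omega)|\le\alpha^{\#\omega}\le V(\omega)$. Thus $\Delta:=\phi-\psi_\beta$ satisfies
\[
\|\Delta\|:=\sup_\omega\frac{|\Delta(\omega)|}{V(\omega)}<\infty .
\]
We will show that $\|\Delta\|\le\|\Delta\|/2$, which proves the proposition.

By Theorem \ref{main}(a), $\psi_\beta$ satisfies \eqref{mleq} for $\beta$ near $0$. Both sides are power series in $\beta$, so it satisfies \eqref{mleq} whenever $|\beta|\sqrt D\le1/(2K)$. Hence $\Delta$ satisfies \eqref{mleq}, and it vanishes on the null sequence.

Let $\omega=(e\rho,\dots)$, where $e$ is unmarked, and let $n:=|e\rho|$. Replace the marked edges by staples, apply \eqref{mleq} at $e$, and sum over the staples. This gives
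\begin{equation}\label{marked}
\Delta(\omega)=\Delta(\bar e\rho,\dots)-\Delta(e\,\overline{e^{-1}}\,e\rho,\dots)+R_1+R_2 .
\end{equation}
Here $R_1$ collects the splittings at unmarked occurrences of $e^{\pm1}$ in $\rho$, and $R_2$ those at occurrences inside the staples.

An unmarked occurrence $j$ steps after $e$ gives pieces of lengths at most $j$ and $n-j$. So $|R_1|\le(7/\lambda)\|\Delta\|V(\omega)$ by \eqref{vprop}. A marked edge $j$ steps after $e$ has at most one staple containing $e^{\pm1}$. It therefore contributes at most one term $\pm\beta\Delta(\omega')$, where $\omega'$ has one mark fewer and the pieces have lengths at most $j+2$ and $n-j+2$. Hence
\[
|R_2|\le7\lambda^3\alpha^{-1}|\beta|\,\|\Delta\|V(\omega)\le C|\beta|\,\|\Delta\|V(\omega).
\]
The first two marked strings on the right of \eqref{marked} have weight at most $\alpha\lambda^2V(\omega)$. Since $|\beta|\le4/D$, we conclude that $|\Delta(\omega)|\le\|\Delta\|V(\omega)/2$ for large $d$.

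It remains to treat a non-null $\omega=(\bar e\rho,\dots)$ in which every location is marked. Then
\[
\Delta(\omega)=\beta\sum_{\sigma=e_1e_2e_3}\Delta(e_1e_2e_3\rho,\dots).
\]
Apply \eqref{marked} at $e_1$, and then at $e_2$ in each of the two main terms. In all three applications the chosen edge has no other unmarked occurrence, so $R_1=0$. The terms $R_2$ add up to at most $C|\beta|\,\|\Delta\|V(\omega)$. The four remaining strings have one more mark than $\omega$ and at most six more letters. Therefore
\[
|\Delta(\omega)|\le b\,(4\alpha\lambda^6+C|\beta|)\,\|\Delta\|V(\omega)\le\tfrac12\|\Delta\|V(\omega)
\]
for large $d$.
\end{proof}

\section{The mean-field approximation}\label{mfsec}
For a finite set $A$ of edges and matrices $X=(X_e)_{e\in A}$ with $X_{e^{-1}}=X_e^T$, let
\[
\cs(X):=\beta\sum_{p\subseteq A}\tr X_p .
\]
The next proof follows the principle of Chatterjee and Dembo \cite{cd} that the mean-field approximation is valid when the gradient has low complexity. Its first step is a variant of an inequality of Augeri \cite[Lemma 5.1]{au}.

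\begin{lmm}\label{upper}
If $b\le L$, then as $N\to\infty$, uniformly in $A$,
\[
N^{-2}\log\int e^{N^2\cs(Q)}\prod_{e\in A}dQ_e\le|A|\bigl(\Phi(b)+C_L\kappa+o(1)\bigr).
\]
\end{lmm}
\begin{proof}
The gradient of $\cs$ is $\nabla_e\cs(X)=\beta\sum_{\sigma\subseteq A}X_\sigma$, summed over the staples of $e$. Fix $Q$. By Brouwer's theorem there is a family $J=(J_e)_{e\in A}$ with $\|J_e\|\le b$ such that, with $M_e:=M(J_e)$ and $X^t:=tQ+(1-t)M$,
\begin{equation}\label{fix}
J_e=\int_0^1\nabla_e\cs(X^t)\,dt\qquad\text{for all }e\in A .
\end{equation}
Then $\cs(Q)=\cs(M)+\sum_e\ip{J_e}{Q_e-M_e}$. By H\"older's inequality for traces, $\cs(M)\le\frac b4\sum_e\tr|M_e|^4$.

Let $J'_e:=bM_eM_e^TM_e$. Young's inequality $u^3m\le\frac34u^4+\frac14m^4$ shows that $F(bu^3)\le\frac34bu^4+\Phi(b)$ for $u\ge0$. By the convexity of $F_N$ and Lemma \ref{scalar},
\[
\ip{J_e}{M_e}-F_N(J_e)\ge\ip{J'_e}{M_e}-F_N(J'_e)\ge\frac b4\tr|M_e|^4-\Phi(b)-o(1).
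\]
Combining these facts,
\begin{equation}\label{point}
\cs(Q)\le\sum_{e\in A}\bigl(\ip{J_e}{Q_e}-F_N(J_e)\bigr)+|A|(\Phi(b)+o(1)).
\end{equation}

Next we cover the set of all $J$ that arise in this way. Let $\tau:=D^{-1/5}$, and let $T\subseteq A$ contain each edge independently with probability $\tau$. Define $\hat J_e$ by keeping in \eqref{fix} only the staples contained in $T$, and multiplying by $\tau^{-3}$. The staples of $e$ are disjoint, so $\ee\|\hat J_e-J_e\|_2^2\le\beta^2D\tau^{-3}=b^2\tau^2$. Thus for some $T$,
\[
|T|+\sum_e\|\hat J_e-J_e\|_2\le(L+1)\tau|A| .
\]
The family $\hat J$ is determined by $T$ and $(Q_e,M_e)_{e\in T}$. Round these matrices to a $\tau^4$-net of the operator norm unit ball, with at most $(3\tau^{-4})^{N^2}$ points. This changes each $\hat J_e$ by at most $3b\tau$. So the possible $J$ fall into at most
\[
2^{|A|}(3\tau^{-4})^{2(L+1)\tau|A|N^2}\le2^{|A|}e^{C_L\kappa|A|N^2}
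\]
classes, each of diameter at most $C_L\tau|A|$ in the norm $\sum_e\|\cdot\|_2$.

The sum in \eqref{point} is $2$-Lipschitz in $J$ for this norm, so we may replace $J$ by a fixed representative of its class. For fixed $J$, the exponential of $N^2$ times this sum has Haar integral $1$. Summing over the classes completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mf}]
We work with cubes, where the ratio of the number of edges to the number of plaquettes tends to $4/D$. The upper bound is Lemma \ref{upper}.

For the lower bound, fix $m$ and let $t:=I'(m)$. Choose signs $\varepsilon_e$ whose product around every plaquette is the sign of $\beta$. For $\beta<0$, one can give the sign $(-1)^{x_1+\dots+x_{i-1}}$ to the edge from $x$ in direction $i$. Let the $Q_e$ be independent with laws $\nu_{\varepsilon_et\,\mathrm{Id}}$. Their means are scalar matrices. By Lemma \ref{scalar} and convexity, the scalars tend to $\varepsilon_em$, and the relative entropy of each law with respect to Haar measure is $N^2(I(m)+o(1))$. The Gibbs variational principle gives $f(\beta)\ge|\beta|m^4-4I(m)/D$, as required.
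\end{proof}

In particular, taking $m=m_*$ shows that for cubes or tori with sides tending to infinity,
\begin{equation}\label{lower}
\liminf_{N\to\infty}f_N(\beta)\ge m_*^4\,|\beta|\,(1-b_*/b).
\end{equation}

\section{Smallness of the local fields}\label{small}
Fix an admissible sequence. For a function $u$ on edges, let $(Pu)_e$ be the average of $u$ over the $3D$ neighbours of $e$. The operator $P$ is symmetric.

\begin{prop}\label{local}
There are absolute constants $\theta<1$ and $C_1\ge1$ such that if $b\le7/2$, then for every $e$,
\[
h_e\preceq\theta(Ph)_e+C_1(Pq)_e+C_1\kappa .
\]
\end{prop}
\begin{proof}
Take $\ep=1/200$ in Lemma \ref{gl}, and let $r(H):=\ep\|H\|+C_\ep\|H\|_2^2$. Let $\|H\|,\|H^0\|\le4$ and $0<t\le1$, and let $x,y$ be vectors of length at most $1$. Since $g$ and $r$ are Lipschitz, for large $N$ we have
\begin{align}
\frac1{tN}\log\nu_H\bigl(e^{tNx^TQy}\bigr)&=\frac1t\int_0^tx^TM(H+uxy^T)y\,du\nonumber\\
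&\le x^Tg(H^0)y+r(H^0)+C(t+\|H-H^0\|).\label{mgf}
\end{align}

Let $k:=\lceil\sqrt D\rceil$ and $t:=k^{-1/2}$. Divide the staples of $e$ into at most $2D/k$ groups of size at most $k$. Fix a group $\mathcal G$, let $U$ be the set of its edges, and condition on all variables outside $U$. For $e'\in U$, obtain $H^0_{e'}$ from $H_{e'}$ by omitting the staples that meet $U$. Then $H^0_{e'}$ is determined by the conditioning, and $\|H_{e'}-H^0_{e'}\|\le3k|\beta|$.

Let $Y:=\sum_{\sigma\in\mathcal G}Q_\sigma$, and fix unit vectors $x$ and $y$. We bound the conditional expectation of $\exp(tNx^TYy)$ by treating the edges of $U$ one at a time. Each $e'\in U$ occurs in just one staple of the group. Given all other variables, it enters through a factor $\exp(tNx'^TQ_{e'}y')$, where $x'$ and $y'$ have length at most $1$. By \eqref{mgf}, we may replace $Q_{e'}$ by the fixed contraction $g(H^0_{e'})$, at the cost of a factor $\exp(tN(r(H^0_{e'})+Ct+Ck|\beta|))$. After all the replacements, the conditional expectation is bounded by $e^{tNB}$, where
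\[
B:=\sum_{\sigma\in\mathcal G}\Bigl(\prod_{e'\in\sigma}g(\|H^0_{e'}\|)+\sum_{e'\in\sigma}r(H^0_{e'})\Bigr)+C(kt+k^2|\beta|).
\]
The unit sphere has a $(1/k)$-net with at most $(3k)^N$ points. Since $\|Y\|\le k$, the maximum of $x^TYy$ over the net is at least $\|Y\|-2$. By Markov's inequality and a union bound,
\[
\|Y\|\preceq B+3t^{-1}\log(3k)+2 .
\]

In $B$ we may replace $H^0_{e'}$ by $H_{e'}$, after increasing $C$. By the AM--GM inequality and \eqref{gcube}, $\prod_{e'\in\sigma}g(h_{e'})\le\frac1{12}\sum_{e'\in\sigma}h_{e'}$. Summing over the groups and multiplying by $|\beta|$ gives
\[
h_e\preceq\Bigl(\frac b4+3b\ep\Bigr)(Ph)_e+3bC_\ep(Pq)_e+C\Bigl(\frac{\log(3k)}{\sqrt k}+\frac kD\Bigr).
\]
The first coefficient is at most $0.93$, and the last term is at most $C\kappa$.
\end{proof}

For a set $A$ of edges, let $\partial A$ be the set of plaquettes that have some but not all of their edges in $A$.

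\begin{prop}\label{global}
Let $b\le b_0<b_*$. There is a constant $C_2$, depending only on $b_0$, such that for every finite $A$,
\[
\sum_{e\in A}q_e\preceq C_2\Bigl(\frac1D\sum_{p\in\partial A}\min_{e\in p}h_e+\kappa|A|\Bigr).
\]
\end{prop}
\begin{proof}
Let $\cs$ be as in Section \ref{mfsec}, and let $\cs_\partial:=\beta\sum_{p\in\partial A}\tr Q_p$. Given the other edges, $(Q_e)_{e\in A}$ has density proportional to $e^{N^2(\cs+\cs_\partial)}$. The exponent has mean zero under Haar measure, so the normalizing constant is at least $1$ by Jensen's inequality.

Let $\gamma:=b_*/b_0>1$. Then $\Phi(\gamma b)=0$, and Lemma \ref{upper} at coupling $\gamma\beta$ gives
\[
\ee\,e^{N^2((\gamma-1)\cs-\cs_\partial)}\le\int e^{N^2\gamma\cs}\prod_{e\in A}dQ_e\le e^{N^2|A|(C\kappa+o(1))}.
\]
Thus $(\gamma-1)\cs\preceq\cs_\partial+C\kappa|A|$. On the other hand, by Lemma \ref{whp},
\[
c\sum_{e\in A}q_e\preceq\sum_{e\in A}\ip{H_e}{Q_e}\le4\cs+3|\beta|\sum_{p\in\partial A}|\tr Q_p| ,
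\]
and $|\tr Q_p|\preceq3\min_{e\in p}h_e$ for each $p$. Combining these bounds proves the claim.
\end{proof}

\begin{prop}\label{smallprop}
Let $b\le b_0<b_*$. If $d$ is large enough in terms of $b_0$, then $h_e\preceq C\kappa$ for every $e$.
\end{prop}
\begin{proof}
The variables $(h_e,q_e)$ are bounded, so it suffices to consider a limit in law of the whole family along a subsequence. In the limit, almost surely, $q\le h^2\le16$ and the inequalities of Propositions \ref{local} and \ref{global} hold with $\le$ for all $e$ and all finite $A$. The rest of the argument is deterministic.

Let $\eta:=(1-\theta)/(2C_1)$ and $\theta':=(1+\theta)/2$. Let $\tilde q_e:=q_e$ if $h_e>\eta$, and $\tilde q_e:=0$ otherwise. Since $q\le h^2$, we have $h\le\theta'Ph+C_1P\tilde q+C_1\kappa$. Put $t:=C_1\kappa/(1-\theta')$ and $u:=\max\{h-t,0\}$. Then
\begin{equation}\label{usub}
u\le\theta'Pu+C_1P\tilde q .
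\end{equation}
Fix an edge $e_0$, and let $a_e:=(1+t)^{-\operatorname{dist}(e,e_0)}$, with distance measured in the graph of neighbouring edges. These weights are summable, and $Pa\le(1+t)a$. Let $\mathcal Q:=\sum_ea_e\tilde q_e$. Multiply \eqref{usub} by $a$ and sum. Since $t$ is small for large $d$, we get
\begin{equation}\label{l1}
\sum_ea_eu_e\le C\mathcal Q .
\end{equation}

For $t\le y\le\eta$, let $A_y:=\{e:h_e>y\}$ and $a(A_y):=\sum_{e\in A_y}a_e$. For $r>0$, apply Proposition \ref{global} to the finite set $A:=\{e\in A_y:a_e>r\}$. A plaquette in $\partial A$ contains some $e\in A$ and some $e'\notin A$. Either $h_{e'}\le y$, or else $a_{e'}\le r$, in which case $a_e\le(1+t)r$. Therefore
\[
\sum_{e\in A}q_e\le C_2\sum_{e\in A}\bigl(y+\kappa+4\cdot1_{\{a_e\le(1+t)r\}}\bigr).
\]
Integrating over $r$ gives $\mathcal Q\le C_2(y+\kappa+4t)\,a(A_y)\le6C_2\,y\,a(A_y)$. Divide by $y$, integrate, and use \eqref{l1}:
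\[
\mathcal Q\log\frac\eta t\le6C_2\int_t^\eta a(A_y)\,dy\le6C_2\sum_ea_eu_e\le CC_2\mathcal Q .
\]
As $d\to\infty$, $t\to0$ while $\eta$ and $C_2$ stay fixed. So $\mathcal Q=0$ for large $d$. By \eqref{l1}, $h\le t$ everywhere.
\end{proof}

\section{Proof of Theorem \ref{main} (The range of gauge-string duality)}
Part (a) was proved in Section \ref{mle}. In part (b) we have $b\le b_*-2\ep$, so the claim follows from Propositions \ref{smallprop} and \ref{unique}.

For part (c), take cubes with sides $\ell_N\to\infty$. The derivative $f_N'(\beta)$ is the average of $\ee\tr Q_p$ over the plaquettes of the cube. By convexity and \eqref{lower},
\[
|f_N'(\beta)|\ge f_N(\beta)/|\beta|\ge m_*^4(1-b_*/b)-o(1).
\]
Only a vanishing fraction of the plaquettes lie within distance $\sqrt{\ell_N}$ of the boundary. So the same lower bound holds for $|\ee\tr Q_p|$ at some plaquette farther inside. Move this plaquette to a fixed plaquette $p$ by a lattice symmetry, and let $\Lambda_N$ be the image of the cube. If $\ell_N$ grows fast enough, the sets $\Lambda_N$ increase to $\zz^d$.

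If the string formula held for these sets, we would have
\[
m_*^4(1-b_*/b)\le G_\beta(p)<\infty .
\]
When $b\ge10$, that is, $|\beta|\ge5/(d-1)$, this contradicts \eqref{G2}, because $m_*^4(10-b_*)>4$. When $b_*+\ep\le b\le10$ and $d$ is large, it contradicts \eqref{G1}, which gives $G_\beta(p)\le Cd^{-1/2}$. Since $|\beta|\ge(c_*+\ep)/d$ implies $b\ge b_*+\ep$ for large $d$, the proof is complete.\qed

\section{Proof of Theorem \ref{first} (First-order transition)}
We use the following case of the chessboard estimate \cite{fils}. Let $L$ be even, and let $(T_x)_{x\in(\zz/L\zz)^d}$ be a translation invariant family of real random variables. Suppose that its law is reflection positive for all coordinate reflections through midpoints of bonds. Then for bounded $\varphi\ge0$,
\begin{equation}\label{chess}
\ee\,\varphi(T_0)\le\Bigl(\ee\prod_x\varphi(T_x)\Bigr)^{1/L^d}.
\end{equation}

For $\beta\ge0$ and $L\ge4$, this applies to $T_x:=\tr Q_{p_x}$, where $p_x$ is the plaquette at $x$ spanned by the first two coordinate directions. Indeed, bond reflections of the index $x$ in directions $1$ and $2$ correspond to reflections of the torus in hyperplanes through vertices. For these, the two halves are independent and identically distributed given the edges in the hyperplanes. In the other directions they correspond to reflections through midpoints of edges, for which the theory is reflection positive on gauge invariant functions \cite{os}. To see this, use a gauge transformation to set the crossing edges equal to the identity. Each crossing plaquette then contributes a positive definite kernel $\exp(N\beta\Tr(QQ'^T))$.

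All limits in this section are along the subsequence that defines $f$.

\begin{lmm}\label{gap}
There is an absolute constant $\delta>0$ such that the following holds for all large $d$. If $0\le D\beta\le7/2$ and $f'(\beta+)<\delta$, then the string formula holds on the tori.
\end{lmm}
\begin{proof}
Let $\delta\le1/4$, to be chosen below. For $0<t\le\delta$, increase the coupling of the plaquettes $p_x$ from $\beta$ to $\beta+t$. The free energy $f_N(\beta,t)$ of this model is convex in each variable and is within $t$ of $f_N(\beta)$.

In the perturbed model, let $u_{ij}$ be the mean of $\tr Q_p$ for a plaquette in directions $i$ and $j$. Let $\bar q_i$ be the mean of $q_e$ for an edge in direction $i$, where $H_e$ now includes the perturbation, so that $\|H_e\|\le4$. Let $\bar u$ and $\bar q$ be the averages over directions. Choose $\beta'>\beta$ with $f(\beta')-f(\beta)<\delta(\beta'-\beta)$. If $t$ is fixed and small enough, then for large $N$,
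\[
\bar u=\partial_\beta f_N(\beta,t)\le\frac{f_N(\beta')-f_N(\beta)+2t}{\beta'-\beta}<\delta .
\]
By Lemma \ref{basic}, applied conditionally on the other edges,
\[
|u_{ij}|\le3\min\{\bar q_i,\bar q_j\}^{1/2},\qquad c\bar q_i\le2\beta\sum_{j\ne i}u_{ij}+2t .
\]
Averaging the second inequality over $i$ gives $\bar q\le C\delta$. Using it for $i=1$, with $u_{1j}\le3\bar q_j^{1/2}$, gives $\bar q_1\le C\delta^{1/2}$. Hence $u_{12}\le C\delta^{1/4}$.

Return to the unperturbed model. By \eqref{chess} and the convexity of $\log Z$ in $t$,
\[
\ee\,e^{tN^2T_0}\le\Bigl(\frac{Z(\beta,t)}{Z(\beta,0)}\Bigr)^{1/L_N^d}\le e^{tN^2u_{12}} .
\]
By symmetry, $\tr Q_p\preceq C\delta^{1/4}$ for every plaquette. Lemma \ref{whp} then gives $q_e\preceq C\delta^{1/4}$ for every $e$. By Proposition \ref{local}, any limit in law of the family $(h_e)$ satisfies
\[
\sup h\le\theta\sup h+C\delta^{1/4}+C\kappa .
\]
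If $\delta$ is small and $d$ is large, this yields $h_e\preceq\alpha$ for every $e$, and Proposition \ref{unique} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
Let $\beta_c:=\inf\{\beta\ge0:f'(\beta+)\ge\delta\}$ and $\beta_1:=\min\{\beta_c,7/(2D)\}$. For $0\le\beta<\beta_1$, Lemma \ref{gap} gives the string formula. In particular $f_N'(\beta)=\phi_N(p)\to\psi_\beta(p)$, which is continuous in $\beta$. By convexity and \eqref{G1}, $f'(\beta)=\psi_\beta(p)\le Cd^{-1/2}$ on this interval. By \eqref{lower},
\[
m_*^4(\beta_1-b_*/D)\le f(\beta_1)\le Cd^{-1/2}\beta_1 .
\]
Hence $D\beta_1\le b_*+Cd^{-1/2}$. For large $d$ this is less than $7/2$, so $\beta_1=\beta_c$.

In the other direction, $f\ge0$ by Jensen's inequality, so Theorem \ref{mf} gives
\[
\delta\,(b_*/D-\beta_c)\le f(b_*/D)\le C\kappa/D .
\]
This proves that $|d\beta_c-c_*|\le C\kappa$, and also part (a). Part (b) follows because the right derivative of a convex function is right continuous.

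Finally, if $\beta>\beta_c$, then $\liminf\phi_N(p)\ge f'(\beta-)\ge\delta$. But for large $d$, a finite $G_\beta(p)$ is always less than $\delta$: use \eqref{G2} if $b>4/\delta$, and \eqref{G1} otherwise. This proves part (c).
\end{proof}

\section{Proof of Corollary \ref{cor} (Factorization and area law)}
By the string formula and \eqref{prod}, the variance of $\tr Q_l$ tends to $\psi_\beta(l,l)-\psi_\beta(l)^2=0$. This proves the first claim. By \cite[Lemma 14.1]{ch}, every vanishing trajectory from $l$ has at least $\operatorname{area}(l)$ deformations. So Lemma \ref{count} gives
\[
|\psi_\beta(l)|\le K^{|l|}\sum_{k\ge\operatorname{area}(l)}(K|\beta|\sqrt D)^k ,
\]
and $K|\beta|\sqrt D\le1/2$ in the range of part (b) of Theorem \ref{main} when $d$ is large.\qed

\section{Open problems}
The following questions are not settled by this paper.
\begin{enumerate}[1.]
\item What is the range of the string formula when $d=3$ or $d=4$? How small can $d_1$ be in Theorem~\ref{first}?
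\item In high dimensions, does the formula hold all the way up to $\beta_c^-$ for every admissible sequence, and not only for tori?
\item Does $f_N(\beta)$ converge for $\beta>\beta_c^-$? If so, the number $\beta_c$ in Theorem \ref{first} does not depend on the subsequence.
\item Does the jump of $f'$ at $\beta_c$ tend to $m_*^4$ as $d\to\infty$, as Theorem \ref{mf} suggests?
\item Does the first-order transition persist for fixed large $N$?
\end{enumerate}

\end{document}
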